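\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\M{{\mathcal M}}
\def\IDS{{\mathcal N}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\Rot}{Rot}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Dimension of the critical almost Mathieu spectrum]{Proof that the critical almost Mathieu spectrum has positive dimension for almost every frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{AMS subject classification: Primary 47B36; Secondary 11K50, 28A80, 39A45}

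\begin{abstract}
We prove that the spectrum of the critical almost Mathieu operator has positive Hausdorff dimension for almost every frequency, and for every badly approximable one. In the latter case the integrated density of states is H\"older continuous.
\end{abstract}
\maketitle

\section{Introduction}

For irrational $0<\alpha<1$, let $\Sigma_\alpha$ be the spectrum of the critical almost Mathieu operator
$$(Hu)(n)=u(n+1)+u(n-1)+2\cos(2\pi(x+n\alpha))\,u(n)$$
on $\ell^2(\Z)$. It does not depend on $x$. A conjecture attributed to Bellissard predicts that the Hausdorff dimension $\dim_H\Sigma_\alpha$ takes a single value in $(0,\frac12]$ for almost every $\alpha$. See \cite{HLQZ} for the history. Our subject is the lower bound.

\begin{conjecture}
\label{conj}
$\dim_H\Sigma_\alpha>0$ for Lebesgue almost every $\alpha$.
\end{conjecture}

Much is known in the opposite direction. The set $\Sigma_\alpha$ has measure zero \cite{La}, \cite{AK}, and its dimension is at most $\frac12$ for every irrational $\alpha$ \cite{JK}. The dimension vanishes when $\alpha$ is very well approximable \cite{LS}, \cite{ALSZ}. The best lower bound known to us is due to Helffer, Liu, Qu and Zhou.

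\begin{theorem}[\cite{HLQZ}]
There is a dense set of frequencies $\alpha$, of positive Hausdorff dimension, for which $\dim_H\Sigma_\alpha>0$.
\end{theorem}

Their proof rests on the semiclassical analysis of Helffer and Sj\"ostrand \cite{HS}, and needs all but finitely many partial quotients of $\alpha$ to be large. Such frequencies form a null set, which does not contain the golden mean.

Let $a_1,a_2,\ldots$ be the partial quotients of $\alpha$, and let $N_k$ be the denominator of its $k$th convergent. Let $\IDS$ be the integrated density of states of $H$, and put
$$A_E(x)=\begin{pmatrix}E-2\cos2\pi x&-1\\1&0\end{pmatrix},\qquad A_E^{(n)}(x)=A_E(x+(n-1)\alpha)\cdots A_E(x).$$
Our result is the following.

\begin{theorem}
\label{main}
Conjecture \ref{conj} holds. More precisely, there are absolute constants $c,C>0$ such that for each irrational $0<\alpha<1$:

(a) We have
$$\dim_H\Sigma_\alpha\ge\frac{c}{\Lambda(\alpha)},\qquad\text{where }\Lambda(\alpha):=\limsup_{k\to\infty}\frac1k\sum_{j=1}^ka_j^{6/7}.$$
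In particular, the dimension is positive for every badly approximable $\alpha$, and it exceeds a positive absolute constant for almost every $\alpha$.

(b) For all $E\in\Sigma_\alpha$, $x\in\R$, $k\ge1$ and $1\le n\le N_k$,
$$\|A_E^{(n)}(x)\|\le e^{C(a_1+\cdots+a_k)}.$$
If $a_1+\cdots+a_k=O(k)$, then the transfer matrices grow at most polynomially on $\Sigma_\alpha$, and $\IDS$ is H\"older continuous.
\end{theorem}

To our knowledge, neither the positivity of the dimension nor the H\"older continuity was known for the golden mean. We do not prove the other part of Bellissard's prediction, that the dimension is almost everywhere constant. The exponent $6/7$ has not been optimized.

Our main estimate resembles one in the proof by Demeter and Zaharescu \cite{DZ} of the HRT conjecture for $(2,2)$ configurations. They compare $\prod_{n=1}^N|e^{2\pi ix}-e^{2\pi in\alpha}|$, for suitable $N=N_k$, with its periodic model, which collapses to $|e^{2\pi iNx}-1|$. By working through all the intermediate scales of $\alpha$, they obtain bounds that do not depend on $N$. Transfer matrices collapse in a similar way: for $\alpha=p/N$ in lowest terms, Chambers' formula \cite{Ch} reads $\tr A_E^{(N)}(x)=\Delta(E)-2\cos2\pi Nx$. We prove a matrix counterpart of the estimate in \cite{DZ}. On the spectrum, the product of $N_k$ transfer matrices is, after a change of frame, a trigonometric polynomial of degree one that is bounded independently of $k$.

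Since the factors do not commute, the scalar estimate cannot be quoted. A termwise comparison with a periodic model is possible only far from the real axis, where the recurrence splits into two scalar ones. To return to the axis we use the monodromization of Buslaev and Fedotov \cite{BF}, \cite{Fe}, who discovered that matrix polynomials of degree one reproduce themselves from one scale to the next. We include a proof of the version that we need. The new ingredients are a bound for these polynomials that holds at every scale, and a bound for the changes of frame. We also borrow the renormalization viewpoint of \cite{AK}, and the passage from bounded traces to polynomial growth has a precedent in the Fibonacci model \cite{Su}, \cite{IT}.

\section{Proof of the main theorem}

Throughout, $e(z):=e^{2\pi iz}$, $z=x+iy$, and $[\,\cdot\,]$, $\{\cdot\}$ are the integer and fractional parts. Constants implicit in $\lesssim$ and $O(\cdot)$ are absolute unless a subscript shows otherwise, and $C$ is an absolute constant that may change from line to line. The rotation by the angle $\theta$ is $\Rot(\theta)$.

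Let $M:\R\to SL_2(\R)$ be continuous and $1$-periodic. The products associated with the pair $(\alpha,M)$ are defined for $n\in\Z$ by $M^{(0)}=I$ and $M^{(n+1)}(x)=M(x+n\alpha)M^{(n)}(x)$. We say that $(\alpha,M)$ \emph{has a bounded orbit} if $\sup_{n\in\Z}\|M^{(n)}(x)v\|<\infty$ for some $x$ and some $v\ne0$.

Let $t\in\R$ represent the line with angle $\pi t$. The universal cover of $SL_2(\R)$ then acts on $\R$ by increasing homeomorphisms that commute with $t\mapsto t+1$. Put $\omega(g):=g(0)$, so that
\begin{equation}
\label{quasi}
|\omega(gh)-\omega(g)-\omega(h)|\le1.
\end{equation}
If $M$ is homotopic to a constant, its continuous lifts $\widetilde M$ are $1$-periodic. For irrational $\alpha$, the ratio $\omega(\widetilde M^{(n)}(x))/n$ converges uniformly to a constant $\rho$, see \cite{He}. We call $\rho$ \emph{a rotation number} of $(\alpha,M)$. It changes by an integer if we change the lift or replace $M$ with $-M$. By \eqref{quasi},
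\begin{equation}
\label{rho}
\Big|\rho-\frac1n\int_0^1\omega(\widetilde M^{(n)}(x))\,dx\Big|\le\frac1n,\qquad n\ge1.
\end{equation}

We use two standard facts about $H$, see \cite{Jo}, \cite{DS}, \cite{DF}. First, $(\alpha,A_E)$ has a bounded orbit whenever $E\in\Sigma_\alpha$. Second, for a lift of $A_E$ that is continuous in $(E,x)$ and suitably normalized, the rotation number is $1-\IDS(E)$. The function $\IDS$ is continuous, nondecreasing and locally constant off $\Sigma_\alpha$, and it maps $\Sigma_\alpha$ onto $[0,1]$.

Let $\M$ be the set of matrix functions
$$M(z)=\widehat M(-1)e(-z)+\widehat M(0)+\widehat M(1)e(z)$$
with $M(\R)\subset SL_2(\R)$ and $|\tr\widehat M(1)|=1$. Note that $\widehat M(1)$ and $\widehat M(-1)$ are complex conjugates of rank one. Let $\M_R$ be the compact subset defined by $\sup_\R\|M\|\le R$. We have $A_E\in\M_7$ for $E\in\Sigma_\alpha$.

Everything rests on the next proposition, which passes from one scale to the next.

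\begin{proposition}
\label{P}
There is an absolute constant $R\ge7$ with the following property. Let $0<\alpha<1$ be irrational, $a:=[1/\alpha]$ and $\alpha':=\{1/\alpha\}$. Let $M\in\M_R$ be homotopic to a constant, and assume that $(\alpha,M)$ has a bounded orbit.

Then there are $M'\in\M_R$, homotopic to a constant, and a continuous $\Psi:\R\to SL_2(\R)$, such that $(\alpha',M')$ has a bounded orbit and
\begin{equation}
\label{rel}
\Psi(x+\alpha)=\pm M(x)\Psi(x),\qquad \Psi(x+1)M'(x/\alpha)=\Psi(x),
\end{equation}
\begin{equation}
\label{psibound}
\sup_{[0,1]}\|\Psi\|^2\lesssim K:=\sup_\R\|M^{(a)}\|.
\end{equation}
Moreover, $(\alpha,M)$ has a rotation number $\rho=O(1)$ such that $-\rho/\alpha$ is a rotation number of $(\alpha',M')$.
\end{proposition}

\begin{remark}
The output $M'$ lies in the same compact set as the input $M$, and no constant depends on $\alpha$. The proposition can therefore be iterated indefinitely.
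\end{remark}

\begin{proof}
\emph{Step 1: the choice of $R$.} We find an absolute $R\ge7$ such that, whenever $\gamma\in\R$, $L\in\M$ and $(\gamma,L)$ has a bounded orbit,
\begin{equation}
\label{gauge}
U(z+\gamma)^{-1}L(z)U(z)\in\M_R
\end{equation}
for some $U(z)=U_1\Rot(j\pi z)U_2$ with $j\in\{0,1\}$, $U_1,U_2\in GL_2(\R)$ and $\det U=1$. Such conjugations preserve the existence of a bounded orbit. The determinant can be corrected at the end with a scalar and with $\diag(1,-1)$, so we ignore it.

We first arrange that $L\in\M$ satisfies
\begin{equation}
\label{osc}
\sup_{x\in\R}\|L(x)-\widehat L(0)\|\le3.
\end{equation}
If the range of $\widehat L(1)$ is a real line, move it to the first axis. The second row $(c,d)$ of $L$ is then constant. Since $\det L=1$, the first row of $\widehat L(1)$ is a multiple of $(c,d)$, and $c\neq0$ because $\tr\widehat L(1)\ne0$. Conjugation by an upper triangular matrix makes $d=0$. Only the upper left entry of $L$ now depends on $x$, and \eqref{osc} holds.

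If the range is not real, an element of $GL_2(\R)$ moves it to either eigenline of the rotations. Identifying $\R^2$ with $\C$, we may thus assume
$$L(x)\xi=(p_0+p_1e(x))\,\xi+(q_0+q_1e(x))\,\bar\xi,\qquad |p_1|=1.$$
The identity $\det L=1$ says that $|p_0|^2=|q_0|^2+|q_1|^2$ and $\bar p_0p_1=\bar q_0q_1$. Hence $|q_0|^2|q_1|^2=|q_0|^2+|q_1|^2$, and so $\min(|q_0|,|q_1|)\le\sqrt2$. If $|q_1|\le\sqrt2$, we have \eqref{osc}. Otherwise we conjugate by $\Rot(\pi x)$, which turns $L$ into
$$\xi\mapsto e(-\gamma/2)\big((p_0+p_1e(x))\,\xi+(q_1+q_0e(-x))\,\bar\xi\,\big).$$
This belongs to $\M$ and satisfies \eqref{osc}.

Next, conjugate by a constant rotation so that
$$\widehat L(0)=\begin{pmatrix}t&\sigma\\ \sigma'&t\end{pmatrix},\qquad|\sigma|\ge|\sigma'|.$$
Averaging $\det L=1$ and using \eqref{osc} gives $|t^2-\sigma\sigma'|\le10$. If $|\sigma|\le10$, then $L=O(1)$ and we are done. Otherwise $|t|\le2|\sigma|$, and
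$$L_{12}=\sigma+O(1),\qquad |L_{12}|\ge|\sigma|/2,\qquad L_{12}L_{21}=t^2+O(1+|t|).$$
Put $s=t$ if $|t|\ge1$, and $s=1$ otherwise. A diagonal conjugation multiplies $L_{12}$ by $s/\sigma$ and $L_{21}$ by $\sigma/s$. After that all four entries are $t+O(1)$, and a further rotation gives $L=\diag(2t,0)+O(1)$.

If $|t|$ exceeds a large absolute constant, then $L$ preserves the cone $|v_1|\ge|v_2|$ and at least doubles $|v_1|$ there. Likewise $L^{-1}$ preserves the cone $|v_2|\ge|v_1|$ and at least doubles $|v_2|$. This excludes a bounded orbit. Therefore $t=O(1)$, and \eqref{gauge} follows.

\smallskip
\emph{Step 2: comparison with a periodic model.} Let $L\in\M_R$, $\gamma\in\R$ and $\tau:=\tr\widehat L(-1)$. We claim that for an absolute $Y\ge1$ there are $1$-periodic holomorphic functions $B$ and $g$ on $\{y>Y\}$, with $\det B=1$, $\|B\|\lesssim1$, $|g|\le1$ and $g(i\infty)=0$, such that
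\begin{equation}
\label{split}
L(z)B(z)=B(z+\gamma)\diag(\lambda(z),\lambda(z)^{-1}),\qquad\lambda(z)=\tau e(-z)e^{g(z)}.
\end{equation}

Put $\zeta=e(z)$. The matrix $\tau^{-1}\widehat L(-1)$ is a rank one idempotent of norm $O(1)$. So after a bounded conjugation in $SL_2(\C)$, the entries of $\zeta L$ satisfy $l_{11}=\tau+O(|\zeta|)$ and $l_{12},l_{21},l_{22}=O(|\zeta|)$. The lines spanned by $(1,u)$ and $(s,1)$ are invariant if
$$u(z+\gamma)=\frac{l_{21}(z)+l_{22}(z)u(z)}{l_{11}(z)+l_{12}(z)u(z)},\qquad s(z)=\frac{l_{22}(z)s(z+\gamma)-l_{12}(z)}{l_{11}(z)-l_{21}(z)s(z+\gamma)}.$$
For large $Y$ these are fixed point equations for contractions on the set of holomorphic functions of $|\zeta|<e^{-2\pi Y}$ bounded by $\frac12$. The columns $(1,u)$ and $(s,1)/(1-us)$ give $B$, and $\lambda=(l_{11}+l_{12}u)/\zeta$. This proves the claim.

Now let $\gamma>0$ be irrational. Write $g=\sum_{n\ge1}g_ne(nz)$, so that $|g_n|\le e^{2\pi nY}$. We compare each harmonic with the nearest $\gamma$-periodic one. With $m_n$ the integer nearest to $n\gamma$, put
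$$h(z):=\sum_{n\gamma<1/2}g_n\frac{e(nz)}{e(n\gamma)-1}+\sum_{n\gamma>1/2}g_n\frac{e(nz)-e(m_nz/\gamma)}{e(n\gamma)-1}.$$
In the first sum the denominators have modulus at least $4\gamma$. In the second, $m_n/\gamma\ge n/2$, so the numerator has modulus at most $2\pi|z|\,|n-m_n/\gamma|\,e^{-\pi ny}$, while the denominator has modulus at least $4|n\gamma-m_n|$. The small divisors cancel. Thus $h$ is holomorphic for $y>2Y$, it satisfies $h(z+\gamma)-h(z)=g(z)$, and
\begin{equation}
\label{hbound}
|h(z)|\lesssim\frac{|z|}{\gamma}e^{-\pi y}\qquad\text{for }y\ge Y_1:=2Y+1.
\end{equation}

For any real $b$ with $e(b-\gamma/2)=\tau$, define
$$f(z):=e\Big(-\frac{(z-b)^2}{2\gamma}\Big)e^{h(z)},\qquad F(z):=B(z)\diag(f(z),f(z)^{-1}).$$
Then $\det F=1$, $F(z+\gamma)=L(z)F(z)$, and
\begin{equation}
\label{Fbound}
\|F(z)^{\pm1}\|\lesssim\exp\Big(\frac{2\pi|x-b|y}{\gamma}+|h(z)|\Big).
\end{equation}
We call $F$ the \emph{model solution} for $(\gamma,L,b)$. Its conjugate $F^*(z):=\overline{F(\bar z)}$ solves the same equation near $-i\infty$.

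\smallskip
\emph{Step 3: there is no real invariant line.} Let $L\in\M_R$ and $\gamma\in\R$. We show that no holomorphic $1$-periodic map $\ell:\{|y|<Y_1+1\}\to\C\mathbb P^1$ that is real on $\R$ can satisfy $L(z)\ell(z)=\ell(z+\gamma)$.

Suppose that $\ell$ does. View it as a meromorphic function, and let $z_j$ be its poles in $0\le x<1$, $|y|<Y_1$, repeated according to multiplicity. Put $v=(\ell,1)\prod_j\sin\pi(z-z_j)$, or $v=(1,0)$ if $\ell\equiv\infty$. On $|y|<Y_1$ the vector $v$ is holomorphic, has no zeros, is real on $\R$, and satisfies $v(z+1)=\pm v(z)$. Hence
$$L(z)v(z)=\kappa(z)v(z+\gamma),$$
where $\kappa$ is holomorphic, $1$-periodic, without zeros and real on $\R$. The function $I(y):=\int_0^1\log|\kappa(x+iy)|\,dx$ is affine and even, so it is constant.

On $Y<y<Y_1$, some coordinate $\phi$ of $B^{-1}v$ is not identically zero. By \eqref{split}, $\kappa(z)\phi(z+\gamma)=\lambda(z)^{\pm1}\phi(z)$. Integrating the logarithm of the modulus over a period gives $I(y)=\pm2\pi y$, a contradiction.

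\smallskip
\emph{Step 4: the construction of $\Psi$ and $M'$.} Replacing $M$ with $-M$ if necessary, choose $b\in[0,\frac12)$ with $e(b-\alpha/2)=\tr\widehat M(-1)$. Let $F$ be the model solution for $(\alpha,M,b)$.

The quotient of $\C\times\C^2$ by $(z,v)\sim(z+\alpha,M(z)v)$ is a holomorphic vector bundle over $\C/\alpha\Z$. Its sections are the solutions of $\psi(z+\alpha)=M(z)\psi(z)$. Extend it to a bundle $\mathcal E_0$ over the sphere $\C/\alpha\Z\cup\{\pm i\infty\}$, using the columns of $F$ and $F^*$ as frames at the two ends. Its determinant bundle is trivial. By the Birkhoff--Grothendieck theorem \cite{Gr}, $\mathcal E_0\cong\mathcal O(n)\oplus\mathcal O(-n)$ for some $n\ge0$. Define $\mathcal E_1$ in the same way from $(\alpha,-M,b+\frac12)$.

We claim that one of these two bundles is trivial. If $\mathcal E_0$ is not, it has a nonzero section that vanishes at $+i\infty$. Multiply this section by $e(-z/2\alpha)$. By \eqref{hbound} and \eqref{Fbound}, we get a nonzero entire solution of $\psi_0(z+\alpha)=-M(z)\psi_0(z)$ such that, locally uniformly in $x$,
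$$\|\psi_0(z)\|\lesssim_{\psi_0}\exp\Big(\frac{2\pi}{\alpha}\Big(|x-b|-\frac12\Big)|y|\Big).$$
Passing to $\psi_0+\psi_0^*$ or $i(\psi_0-\psi_0^*)$, we may assume that $\psi_0$ is real on $\R$. If $\mathcal E_1$ is not trivial either, we get a nonzero solution of $\psi_1(z+\alpha)=M(z)\psi_1(z)$ obeying the same bound with $b+\frac12$ in place of $b$.

The entire function $\det(\psi_0,\psi_1)$ changes sign under $z\mapsto z+\alpha$. On the strip $|x-b-\frac14|\le\frac\alpha2$ we have
$$|x-b|+|x-b-\tfrac12|\le\max(\alpha,\tfrac12)<1,$$
so the determinant tends to zero at both ends of this strip. By Liouville's theorem it vanishes identically. The same argument, centered at $b+\frac34$, gives $\det(\psi_0(z-1),\psi_1(z))=0$. So the line spanned by $\psi_0$, extended across the zeros of $\psi_0$, is $1$-periodic, real and invariant. This contradicts Step 3, and the claim follows.

Changing the sign of $M$ again if necessary, we assume that $\mathcal E_0$ is trivial, now with $b\in[0,1)$. Its space of sections is two dimensional and is preserved by $\psi\mapsto\psi^*$. Thus it has a basis that is real on $\R$. The determinant of this basis is a nonzero real constant, which we normalize to be 1. Let $\Psi$ have these columns. Then $\Psi=FG$ near $+i\infty$, where $G$ is $\alpha$-periodic, has determinant 1 and has a limit $G_\infty$ at $+i\infty$.

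Define $M'(z/\alpha):=\Psi(z+1)^{-1}\Psi(z)$. Then $M'$ is entire, $1$-periodic and real on $\R$, with determinant 1, and \eqref{rel} holds. Since $B$ is $1$-periodic,
$$M'(z/\alpha)=G(z+1)^{-1}\diag\Big(\frac{f(z)}{f(z+1)},\frac{f(z+1)}{f(z)}\Big)G(z).$$
By \eqref{hbound}, $f(z+1)/f(z)=\tau'e(-z/\alpha)(1+o(1))$ as $y\to+\infty$ with $x$ bounded, where $|\tau'|=1$. Hence $e(w)M'(w)\to G_\infty^{-1}\diag(0,\tau')G_\infty$ as $\Im w\to+\infty$. Together with reality, this shows that $M'\in\M$.

If $x,x'\in[0,1)$ and $x+n\alpha=x'+m$ with $m,n\in\Z$, then \eqref{rel} gives
\begin{equation}
\label{transfer}
M^{(n)}(x)=\pm\Psi(x')\,M'^{(-m)}(x/\alpha)\,\Psi(x)^{-1}.
\end{equation}
As $n$ runs through $\Z$, so does $m$. Therefore $(\alpha',M')$ has a bounded orbit.

Apply Step 1 with $\gamma=1/\alpha$ and $L=M'$. Replace $M'$ with the matrix \eqref{gauge}, and $\Psi(z)$ with $\Psi(z)U(z/\alpha)$. The relations \eqref{rel} and \eqref{transfer} persist, and now $M'\in\M_R$. By \eqref{Fbound} and the form of $U$,
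\begin{equation}
\label{growth}
\|\Psi(z)\|\lesssim_\Psi e^{3\pi|y|/\alpha}\qquad\text{for }0\le x\le1.
\end{equation}

\smallskip
\emph{Step 5: the proof of \eqref{psibound}.} Put $\gamma=1/\alpha>1$ and $\Phi(w)=\Psi(\alpha w)$. Then \eqref{rel} implies
\begin{equation}
\label{Phi}
\Phi(w+1)=\pm M(\alpha w)\Phi(w),\qquad\Phi(w+\alpha')M'(w)=\pm M^{(-a)}(\alpha w)\Phi(w).
\end{equation}
Let $\mu$ be the maximum of $\|\Phi\|$ on the rectangle $0\le\Re w\le\gamma$, $|\Im w|\le Y_1$, and let it be attained at $w_0$. We will prove that $\mu^2\lesssim K$.

Let $F'$ be a model solution for $(\gamma,M',b')$ with $b'\in[0,1)$. By \eqref{hbound} and \eqref{Fbound},
$$\|F'(w)^{\pm1}\|\lesssim e^{2\pi\Im w}\qquad\text{for }0\le\Re w\le\gamma,\ \Im w\ge Y_1.$$
By \eqref{rel}, the product $\Phi F'$ is $\gamma$-periodic. Choose an integer $J\in[3\gamma,4\gamma]$. Then $e(Jw/\gamma)\Phi(w)F'(w)$ is $\gamma$-periodic, and by \eqref{growth} it is bounded on $\Im w\ge Y_1$. The maximum principle bounds its norm there by the maximum on the line $\Im w=Y_1$, which is $O(\mu)$.

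It follows that $\|\Phi\|\lesssim\mu$ for $0\le\Re w\le\gamma$ and $Y_1\le\Im w\le Y_1+1$. By conjugation, the same holds below the real axis. With $x_0:=\Re w_0$, the first relation in \eqref{Phi} now gives
\begin{equation}
\label{normal}
\|\Phi(x_0+w)\|\le C^{1+|\Re w|}\mu\qquad\text{for }|\Im w|\le Y_1+1.
\end{equation}

Let $r(w)$ be a row of $\mu^{-1}\Phi(x_0+w)$ with $\|r(i\Im w_0)\|\ge\frac12$. Since $\det\Phi=1$, for any matrix $X$ the determinant formed by a row of $X\Phi$ and the same row of $\Phi$ is, up to sign, an entry of $X$. Also $\sup_\R\|M^{(-a)}\|=K$. So \eqref{Phi} gives, for real $w$,
$$|\det(r(w+1),r(w))|\le\frac{R}{\mu^2},\qquad|\det(r(w+\alpha')M'(x_0+w),r(w))|\le\frac{K}{\mu^2}.$$

Suppose that $\mu^2/K\to\infty$ along some sequence of data. Then $\mu\to\infty$, because $K\ge1$. By \eqref{normal} and Montel's theorem, we may pass to a subsequence along which $r$ converges locally uniformly on $|\Im w|<Y_1+1$. The limit $r_\infty$ is real on $\R$ and is not identically zero. We may also assume that $\alpha'\to\gamma_\infty$ and $M'(x_0+\cdot)\to L\in\M_R$.

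In the limit both determinants vanish on $\R$, and hence on the strip. The kernel of $r_\infty$, extended across the zeros of $r_\infty$, is then a real $1$-periodic line that is invariant for $(\gamma_\infty,L)$. This contradicts Step 3. Thus $\mu^2\lesssim K$, which implies \eqref{psibound}.

\smallskip
\emph{Step 6: rotation numbers.} Lift $\Psi|_\R$ continuously to $\widetilde\Psi$. The function $\widetilde M(x):=\widetilde\Psi(x+\alpha)\widetilde\Psi(x)^{-1}$ is a lift of $\pm M$, so it is $1$-periodic. Consequently $\widetilde{M'}(x/\alpha):=\widetilde\Psi(x+1)^{-1}\widetilde\Psi(x)$ defines a $1$-periodic lift of $M'$, and $M'$ is homotopic to a constant. Let $\rho$ and $\rho'$ be the rotation numbers of these lifts. Computing $\lim_{x\to+\infty}\omega(\widetilde\Psi(x))/x$ with steps of length $\alpha$, and then with steps of length 1, we get $\rho/\alpha=-\rho'$.

Some entry of $\Phi(w_0)$ has modulus at least $\mu/2$. By \eqref{normal}, Montel's theorem and Hurwitz's theorem, this entry has $O(1)$ zeros in $[x_0,x_0+1]$. So one column of $\Psi$ turns through an angle $O(1)$ on $[\alpha x_0,\alpha x_0+\alpha]$. By \eqref{quasi}, this gives $\omega(\widetilde M(\alpha x_0))=O(1)$. Since $M\in\M_R$, the function $\omega(\widetilde M(x))$ has bounded derivative, and thus it is $O(1)$ everywhere. Now \eqref{rho} with $n=1$ gives $\rho=O(1)$.
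\end{proof}

Put $\alpha_0=\alpha$, $\alpha_{k+1}=\{1/\alpha_k\}$ and $\beta_k=\alpha_0\cdots\alpha_k$. Recall that
\begin{equation}
\label{cf}
a_{k+1}=[1/\alpha_k],\quad\alpha_k\alpha_{k+1}<\frac12,\quad\frac1{2N_{k+1}}<\beta_k<\frac1{N_{k+1}},\quad N_{k+2}\ge2N_k.
\end{equation}
Iterating the proposition gives the following.

\begin{corollary}
\label{Cor}
Let $E\in\Sigma_\alpha$. There are $M_k\in\M_R$, homotopic to constants, with $M_0=A_E$, and rotation numbers $\rho_k=O(1)$ of $(\alpha_k,M_k)$, such that
\begin{equation}
\label{rhok}
\rho_0\equiv1-\IDS(E),\qquad\rho_{k+1}\equiv-\rho_k/\alpha_k\pmod1.
\end{equation}
Moreover, with $K_j:=\sup_\R\|M_j^{(a_{j+1})}\|$,
\begin{equation}
\label{prod}
\sup_{|n|\le N_k}\sup_\R\|A_E^{(n)}\|\le C^{k}K_0\cdots K_{k-1},\qquad k\ge1.
\end{equation}
\end{corollary}

\begin{proof}
Only \eqref{prod} needs an argument. Let $S_j(t):=\sup_{|n|\le t}\sup_\R\|M_j^{(n)}\|$. By \eqref{transfer} and \eqref{psibound}, $S_j(t)\lesssim K_jS_{j+1}(\alpha_jt+1)$. Start from $t=N_k$ and apply this $k$ times. By \eqref{cf}, the final argument is at most
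$$N_k\beta_{k-1}+1+\alpha_{k-1}+\alpha_{k-1}\alpha_{k-2}+\cdots\le5,$$
and $S_k(5)\le R^5$.
\end{proof}

\begin{remark}
Let $\Psi_j$ be the function produced at the $j$th step, and put $\Theta_k(x)=\Psi_0(x)\Psi_1(x/\beta_0)\cdots\Psi_{k-1}(x/\beta_{k-2})$. Induction on \eqref{rel} gives
$$A_E^{((-1)^kN_k)}(x)=\pm\Theta_k(x+\beta_k)\,M_k(x/\beta_{k-1})\,\Theta_k(x)^{-1}.$$
This is the counterpart of \cite[Proposition 2.1]{DZ} announced in the introduction. We will only use its consequence \eqref{prod}.
\end{remark}

We turn to Theorem \ref{main}, starting with part (b). The bound on the transfer matrices follows from \eqref{prod}, because $K_j\le R^{a_{j+1}}$. If $a_1+\cdots+a_k=O_\alpha(k)$, this bound is polynomial in $n$, since $N_k$ grows at least exponentially.

To pass to $\IDS$, suppose that $\sup_\R\|A_E^{(m)}\|\le S$ for $0\le m\le n$. We claim that
\begin{equation}
\label{ids}
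|E'-E|\le\frac1{4nS^2}\quad\Longrightarrow\quad|\IDS(E')-\IDS(E)|\le\frac4n.
\end{equation}
Indeed, the matrices $D_m:=(A_E^{(m)})^{-1}A_{E'}^{(m)}$ satisfy
$$D_{m+1}=\big(I+(E'-E)(A_E^{(m+1)})^{-1}\diag(1,0)A_E^{(m)}\big)D_m.$$
So $\|D_n-I\|\le e^{1/4}-1<\frac12$ throughout the stated range of $E'$. The lift of $D_n$ that equals the identity at $E'=E$ therefore has $|\omega|\le\frac12$. Now \eqref{quasi} and \eqref{rho} give \eqref{ids}.

Assume that $a_1+\cdots+a_k=O_\alpha(k)$, and take $n=N_k\le e^{a_1+\cdots+a_k}$. We find $C_\alpha$ such that $|\IDS(E')-\IDS(E)|\lesssim2^{-k/2}$ whenever $E\in\Sigma_\alpha$ and $|E'-E|\le e^{-C_\alpha k}$. Since $\IDS$ is locally constant off $\Sigma_\alpha$, it is H\"older continuous. This proves (b).

The bound $K_j\le R^{a_{j+1}}$ is too weak for part (a), because the partial quotients of a typical $\alpha$ have infinite mean. We improve it when the rotation number is close to $\frac12$, that is, at the center of a band. That the center plays a special role is familiar from \cite{HS}. The claim is that
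\begin{equation}
\label{center}
\dist(\rho_j,\tfrac12+\Z)\lesssim\alpha_j\quad\Longrightarrow\quad\log K_j\lesssim a_{j+1}^{6/7}.
\end{equation}

While proving this we write $\alpha,a,M,\rho$ for $\alpha_j,a_{j+1},M_j,\rho_j$, and we may assume that $\alpha$ is small. We have $\tr M(x)=T+2\cos2\pi(x-x_1)$ for some real $T$ and $x_1$. Replacing $M$ with $-M$ if necessary, assume that $T\ge0$. Fix a lift $\widetilde M$ of $M$, and let $\rho$ be the corresponding rotation number.

For $g$ in the universal cover, let $\rot(g):=\lim\omega(g^m)/m$. This is continuous in $g$, and $|\omega(g^m)-m\rot(g)|\le1$. Also
$$\cos(\pi\rot(g))=\chi(\tfrac12\tr g),\qquad\chi(t):=\max(-1,\min(1,t)).$$
Write $g+\delta$ for $g$ followed by the translation by $\delta$. The function $\cos\pi t$ oscillates by $\gtrsim l^2$ on each interval of length $l\le1$. Hence, for small $\delta$,
$$\rot(\widetilde M(x)+\delta)=\rot(\widetilde M(x))+O(|\delta|^{1/2}).$$

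For $0\le i<m$, the homeomorphism $\widetilde M(x+i\alpha)$ lies between $\widetilde M(x)-Cm\alpha$ and $\widetilde M(x)+Cm\alpha$. Take $m=[\alpha^{-1/3}]$. By monotonicity,
$$\frac1m\,\omega(\widetilde M^{(m)}(x))=\rot(\widetilde M(x))+O\Big(\sqrt{m\alpha}+\frac1m\Big),$$
and \eqref{rho} gives
\begin{equation}
\label{adiab}
\rho=\int_0^1\rot(\widetilde M(x))\,dx+O(\alpha^{1/3}).
\end{equation}

Suppose that $T>0$. Then $\tr M>-2$, so $\rot(\widetilde M(x))$ is never an odd integer. After subtracting an even integer, it takes values in $(-1,1)$. It is nonzero exactly on the set $\{\tr M<2\}$, which is an arc or is empty, so it does not change sign. Modulo 1, the integral in \eqref{adiab} therefore equals $\pm\varphi(T)$, where
$$\varphi(T):=\frac1\pi\int_0^1\arccos\chi\Big(\frac T2+\cos2\pi x\Big)\,dx.$$
We have $\varphi\ge0$, $\varphi(0)=\frac12$ and $\frac12-\varphi(T)\gtrsim\min(T,1)$. So the hypothesis of \eqref{center} forces $T\lesssim\alpha^{1/3}$. This is of course also true if $T=0$.

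It follows that the eigenvalues of $M(x)$ have modulus at most $1+C\alpha^{1/6}$. Now take $m=[\alpha^{-1/6}]$. Putting $M(x)$ in triangular form shows that $\|M(x)^i\|\lesssim m$ for $0\le i\le m$. Write each factor of $M^{(i)}(x)$ as $M(x)+O(m\alpha)$ and expand. This gives
$$\|M^{(i)}(x)\|\lesssim m(1+Cm^2\alpha)^m\lesssim m,\qquad0\le i\le m.$$
Splitting $M^{(a)}$ into blocks of length at most $m$, we get $\log K_j\lesssim a^{5/6}\log(2a)\lesssim a^{6/7}$. This proves \eqref{center}.

It remains to find many energies for which the hypothesis of \eqref{center} holds at all scales. For a sequence $d=(d_i)_{i\ge1}$ of zeros and ones, put $n_k=[a_{k+1}/2]+d_i$ if $k=4i$ with $i\ge1$, and $n_k=[a_{k+1}/2]$ for all other $k\ge0$. Define
$$r_k=r_k(d):=\sum_{j\ge k}(-1)^{j-k+1}\alpha_k\cdots\alpha_j\,n_j.$$
Since $\alpha_jn_j\le\frac32$, \eqref{cf} gives $|r_k|\le6$. Also $r_k=-\alpha_k(n_k+r_{k+1})$, and so
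\begin{equation}
\label{rk}
r_{k+1}\equiv-r_k/\alpha_k\pmod1,\qquad r_k=-\tfrac12+O(\alpha_k).
\end{equation}
Choose $E(d)\in\Sigma_\alpha$ with $1-\IDS(E(d))\equiv r_0(d)\pmod1$, and apply Corollary \ref{Cor} to this energy.

Comparing \eqref{rhok} with \eqref{rk}, we see by induction that $\rho_k-r_k=m_k\alpha_k+l_k$ with integers $m_k,l_k$, where $m_0=0$ and $m_{k+1}=-l_k$. Since $\rho_k$ and $r_k$ are $O(1)$, we have $|m_{k+1}|\le\alpha_k|m_k|+C$. Hence $m_k=O(1)$, by \eqref{cf}. Therefore $\dist(\rho_k,\frac12+\Z)\lesssim\alpha_k$ for every $k$. From \eqref{center} and \eqref{prod} we conclude that
\begin{equation}
\label{good}
\sup_{|n|\le N_k}\sup_\R\|A_{E(d)}^{(n)}\|\le\exp\Big(C\sum_{j=1}^ka_j^{6/7}\Big),\qquad k\ge1.
\end{equation}

Let $d$ and $d'$ first differ at the index $i$. Since $\beta_{k+4}\le\beta_k/4$,
$$\tfrac23\beta_{4i}\le|r_0(d)-r_0(d')|\le\tfrac43\beta_{4i}\le\tfrac13.$$
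With $k=4i+9$, \eqref{cf} then gives
$$|\IDS(E(d))-\IDS(E(d'))|>\frac1{3N_{4i+1}}>\frac4{N_k}.$$
We may assume that $\Lambda(\alpha)<\infty$. Combine \eqref{ids} for $n=N_k$ with \eqref{good} and with the bound $N_k\le\prod_{j\le k}(a_j+1)$. This gives
$$|E(d)-E(d')|\ge\exp\Big(-C\sum_{j=1}^{4i+9}a_j^{6/7}\Big)\gtrsim_\alpha e^{-C\Lambda(\alpha)i}.$$

Thus $E(d)\mapsto\sum_id_i2^{-i}$ is a well defined map from a subset of $\Sigma_\alpha$ onto $[0,1]$, and it is H\"older with exponent $\log2/(C\Lambda(\alpha))$. The Hausdorff dimension of $\Sigma_\alpha$ is at least this exponent.

Finally, $a_1^{6/7}$ is integrable with respect to the Gauss measure. By the ergodic theorem, $\Lambda(\alpha)$ equals the same finite constant for almost every $\alpha$. This completes the proof of Theorem \ref{main}. \qed

\end{document}
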